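\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Theo}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\numberwithin{equation}{section}
\numberwithin{Lem}{section}

\begin{document}

\title[Everywhere gradient regularity]{Everywhere gradient regularity for parabolic equations and Uhlenbeck systems with no bound on the ellipticity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study locally bounded weak solutions of $\partial_t u-\Div a(x,t,Du)=0$, where $a$ is strongly monotone with $p$-growth, $1<p<\infty$. The vector field is only continuous in the gradient variable and only measurable in time. For equations we prove that $Du$ is locally bounded if $x\mapsto a(x,t,\xi)$ is Dini continuous, and that Dini's condition is necessary for every $p$. For systems with Uhlenbeck structure we prove the same bound for H\"older continuous coefficients. Thus, under standard growth, the Lipschitz estimate of nonlinear Schauder theory needs no upper bound on $D_\xi a$. As a consequence, the singular set in B\"auerlein's partial regularity theorem is empty for equations, and for H\"older continuous solutions of Uhlenbeck systems.
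\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with gradient bounds for weak solutions $u:\Omega_T\to\R^N$ of degenerate or singular parabolic systems
\begin{equation}\label{Sys}
\partial_t u-\Div a(z,Du)=0\qquad\text{in }\Omega_T=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^n$ is open and $z=(x,t)$. Nonlinear Schauder theory is usually built on the two conditions
\begin{equation}\label{classical}
\langle D_\xi a(z,\xi)\zeta,\zeta\rangle\ge\nu|\xi|^{p-2}|\zeta|^2
\qquad\text{and}\qquad
|D_\xi a(z,\xi)|\le L|\xi|^{p-2}.
\end{equation}
Together they bound the ellipticity ratio, the quotient of the largest and the smallest eigenvalue of $D_\xi a$. Partial regularity theory gets by with less. Extending work of B\"ogelein, Duzaar and Mingione \cite{BDM}, B\"auerlein \cite{B} proved for vector fields $a(z,u,\xi)$ with H\"older continuous coefficients that $Du$ is H\"older continuous outside a closed null set. He assumes $|a|\le L|\xi|^{p-1}$, but lets $D_\xi a$ grow arbitrarily fast as $|\xi|\to\infty$. For general systems singularities do occur \cite{SY}. For equations and for systems with Uhlenbeck structure one expects regularity everywhere, but the known proofs need control of the ellipticity ratio. We show that this control is superfluous: the second condition in \eqref{classical}, and even the existence of $D_\xi a$, can be dropped from the Lipschitz estimate.

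Let us recall what is known. Under both conditions in \eqref{classical}, gradient regularity goes back to Ural'tseva \cite{Ur} and Uhlenbeck \cite{Uh} in the stationary case, and to DiBenedetto and Friedman \cite{DF,D} in the evolutionary case. H\"older coefficients were treated by Manfredi \cite{Ma} and Misawa \cite{Mi}, and Dini coefficients by Kuusi and Mingione \cite{KM}. Recent contributions cover bounded solutions of $p$-Laplace systems for all $p>1$ \cite{BDGLS} and equations with Orlicz growth \cite{An}. For an unbounded ellipticity ratio, Schauder estimates were a long-standing problem, which De Filippis and Mingione \cite{DM1,DM2} solved in the elliptic case. For $\beta$-H\"older coefficients they allow the ratio to grow like $|\xi|^{q-p}$ with $q/p<1+\beta/n$. In their setting $a$ may itself grow like $|\xi|^{q-1}$, and the restriction is sharp. By our results no restriction on the ratio is needed when $a$ has standard growth.

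The closest earlier results concern uniformly convex integrands with standard growth and no bound on the second derivatives. Fonseca and Fusco \cite{FF} proved that minimizers are Lipschitz continuous in the autonomous case. This was extended to differentiable dependence on $x$ in \cite{FFM}; see also \cite{GMP}. For continuous dependence on $x$, Cupini, Fusco and Petti \cite{CFP} obtained H\"older continuity with every exponent below one. To our knowledge, Lipschitz continuity for H\"older or Dini coefficients was not known in this generality, even for stationary equations with $p=2$.

\section{Assumptions and results}

Let $p>1$, $s\ge2$, $\mu\in[0,1]$ and $0<\nu\le1\le L$. Let $\omega$ be continuous and non-decreasing on $[0,\infty)$ with $\omega(0)=0$. The vector field $a:\Omega_T\times\R^{Nn}\to\R^{Nn}$ is measurable in $t$ and continuous in $\xi$. We impose the \textbf{growth, monotonicity and continuity conditions}
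\begin{align}
&|a(z,\xi)|\le L(\mu+|\xi|)^{p-1},\label{A1}\\
&\big(a(z,\xi_1)-a(z,\xi_2)\big)\cdot(\xi_1-\xi_2)\ge\nu(\mu+|\xi_1|+|\xi_2|)^{p-s}|\xi_1-\xi_2|^s,\label{A2}\\
&|a(x,t,\xi)-a(y,t,\xi)|\le\omega(|x-y|)(\mu+|\xi|)^{p-1}\label{A3}
\end{align}
for almost every $t$, all $x,y\in\Omega$, all $\xi$ and all $\xi_1\ne\xi_2$. The main case is $s=2$. For every $p>1$ it is the integrated form of the first condition in \eqref{classical}. We say that $a$ has \textbf{Uhlenbeck structure} if $a(z,\xi)=\gamma(z,|\xi|)\xi$ with a scalar function $\gamma$. A weak solution is a map
\[
u\in C\big([0,T];L^2(\Omega,\R^N)\big)\cap L^p\big(0,T;W^{1,p}(\Omega,\R^N)\big)
\]
which satisfies \eqref{Sys} in the sense of distributions. We write $Q_R(z_0)=B_R(x_0)\times(t_0-R^2,t_0+R^2)$, and $\mathfrak C$ for the data $n,N,p,s,\nu,L$.

\begin{Theo}[Equations with Dini coefficients]\label{T1}
Let $N=1$, assume \eqref{A1}--\eqref{A3}, and suppose that
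\begin{equation}\label{Dini}
\int_0^1\omega(r)^{\frac1{s-1}}\,\frac{dr}r<\infty .
\end{equation}
Then every locally bounded weak solution of \eqref{Sys} has a locally bounded gradient. There are $C=C(\mathfrak C)$ and $R_0=R_0(\mathfrak C,\omega)>0$ such that
\begin{equation}\label{Est}
\|Du\|_{L^\infty(Q_{R/2}(z_0))}\le C\Big(1+\frac1R\osc_{Q_R(z_0)}u\Big)^{\max\{1,2/p\}}
\end{equation}
whenever $Q_R(z_0)\Subset\Omega_T$ and $R\le R_0$.
\end{Theo}

For $s=2$, condition \eqref{Dini} is the classical Dini condition. It cannot be weakened.

\begin{Theo}[Necessity of Dini's condition]\label{T2}
Let $n\ge2$ and $p>1$, and let $\omega$ be concave with $\int_0^1\omega(r)\frac{dr}r=\infty$. Then there is a time independent vector field on $B_1$ satisfying \eqref{A1}--\eqref{A3} with $N=1$, $s=2$, $\mu=0$, $\nu=\nu(p)$ and $L=2$, for which \eqref{Sys} has a bounded stationary solution whose gradient is unbounded at the origin.
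\end{Theo}

\begin{Theo}[Uhlenbeck systems]\label{T3}
Let $N\ge2$, let $a$ have Uhlenbeck structure, and assume \eqref{A1}--\eqref{A3} with $s=2$ and $\omega(r)=Lr^\beta$, $\beta\in(0,1]$. Then every locally bounded weak solution of \eqref{Sys} satisfies \eqref{Est}, with $C$ and $R_0$ depending on $\mathfrak C$ and $\beta$.
\end{Theo}

\begin{remark}
For $N=1$, local boundedness is automatic if $p>\frac{2n}{n+2}$ \cite[Chapter V]{D}, and for all $p$ in the stationary case. Theorem \ref{T1} covers $a=c(z)\big(|\xi|^{p-2}\xi+b(\xi)\big)$, where $\nu\le c\le L$ is Dini continuous in $x$ and $b$ is \emph{any} continuous monotone field with $|b(\xi)|\le L|\xi|^{p-1}$. With $s=\max\{2,p\}$ it also covers the orthotropic equation
\[
\partial_tu=\sum_{i=1}^nD_i\big(c_i(z)|D_iu|^{p-2}D_iu\big),\qquad\nu\le c_i\le L,
\]
with $c_i$ H\"older continuous in $x$. See \cite{BBLV} for the stationary case with constant coefficients.
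\end{remark}

\begin{remark}
We do not know whether Dini continuity suffices in Theorem \ref{T3}, nor whether \eqref{Dini} is optimal for $s>2$.
\end{remark}

We now return to the setting of \cite[(2.1)--(2.8)]{B}. There $\frac{2n}{n+2}<p\ne2$, and $a(z,u,\xi)$ is of class $C^1$ in $\xi$ (for $\xi\neq0$ if $p<2$). It satisfies $|a|\le L|\xi|^{p-1}$, the first condition in \eqref{classical}, and
\begin{align}
&|D_\xi a(z,u,\xi)|\le L\kappa_M|\xi|^{p-2}\qquad\text{for }0<|\xi|\le M,\label{B1}\\
&|a(z,u,\xi)-a(z_0,u_0,\xi)|\le L\min\big\{(|x-x_0|^2+|t-t_0|)^{\frac\beta2}+|u-u_0|^\beta,1\big\}|\xi|^{p-1},\label{B2}
\end{align}
with an arbitrary non-decreasing function $M\mapsto\kappa_M$. Moreover, $D_\xi a$ has a scale invariant modulus of continuity on bounded sets \cite[(2.4)]{B}, and $a$ is asymptotic to $\tilde a(z,u)|\xi|^{p-2}\xi$ as $\xi\to0$, with H\"older continuous $\tilde a\in[\nu,L]$ \cite[(2.6)--(2.8)]{B}. Let $u$ be a weak solution of $\partial_tu=\Div a(z,u,Du)$. By \cite[Theorems 1 and 2, Remark 2]{B} there is $\alpha\in(0,\beta)$ such that $Du\in C^{\alpha,\alpha/2}$ near every point $z_0$ with
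\begin{equation}\label{crit}
\limsup_{\varrho\downarrow0}|(Du)_{Q_\varrho(z_0)}|<\infty
\qquad\text{and}\qquad
\liminf_{\varrho\downarrow0}\fint_{Q_\varrho(z_0)}|Du-(Du)_{Q_\varrho(z_0)}|^p\,dz=0 .
\end{equation}

\begin{Theo}[The singular set is empty]\label{T4}
In the setting of \cite{B}, assume one of the following:
\begin{enumerate}
\item[(i)] $N=1$;
\item[(ii)] $a$ has Uhlenbeck structure and $u$ is locally H\"older continuous;
\item[(iii)] $a$ has Uhlenbeck structure and does not depend on $u$, and $u$ is locally bounded.
\end{enumerate}
Then \eqref{crit} holds at every point, and hence $Du\in C^{\alpha,\alpha/2}_{\rm loc}(\Omega_T,\R^{Nn})$.
\end{Theo}

\subsection{Strategy of proof}

The usual perturbation argument transfers an excess decay estimate from the frozen problem to $u$. Without an upper bound on $D_\xi a$ no such estimate is available. For equations we follow instead the \textbf{exponential moments}
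\[
Z(h)=\int\eta\,e^{g/\eps}\,dz,\qquad g(x,t)=\frac{u(x+he,t)-u(x,t)}h,
\]
as the step $h$ decreases. Here $e$ is a unit vector and $\eta$ a localizing weight. Let $X$ and $Y$ be the values of $D_eu$ at $x$ and at $x+he$. Up to terms containing $D\eta$,
\[
(h^2Z')'=\frac1{\eps^2}\int\eta\,e^{g/\eps}(X-g)(Y-g)\,dz .
\]
The integrand is negative only where $g$ lies between $X$ and $Y$. There it is controlled by $|X-Y|^2$, which is what monotonicity estimates. Moreover, if $g$ is large at such a point, then so is one of the two gradients, and the degeneracy of $a$ at $\xi=0$ plays no role. For $s=2$ and $\eps\approx\omega(h)$ it follows that halving $h$ increases $\eps\log Z$ by at most $C\omega(h)$. These increments are summable under Dini's condition.

The identity may be seen as an integral substitute for the two-point maximum principle of Ishii and Lions \cite{IL}. The summation over scales is modelled on exponential estimates for dyadic martingales \cite{CWW}. For Uhlenbeck systems we use a different argument, based on a stable form of the maximum principle for $|Du|$.

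\subsection{Plan of the paper}

Section \ref{SPre} contains preliminaries. In Sections \ref{SExp} and \ref{SUhl} we prove a priori estimates at unit scale, for equations and for systems respectively. In Section \ref{SApp} we approximate weak solutions by Lipschitz solutions. The theorems are proved in Section \ref{SPf}.

\section{Notation and preliminaries}\label{SPre}

\subsection{Notation}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\mathfrak C$. We put $s'=s/(s-1)$, write $(f)_Q$ for the mean of $f$ over $Q$, and omit the center of a cylinder if it is the origin. We use the parabolic Sobolev inequality \cite[Chapter I, Proposition 3.1]{D}
\begin{equation}\label{Sob}
\int|\phi|^{q(1+\frac2n)}dz\le C(n,q)\int|D\phi|^q\,dz\;\Big(\sup_t\int\phi^2\,dx\Big)^{\frac qn},
\end{equation}
valid for $q>1$ and $\phi$ vanishing on the lateral boundary of a cylinder.

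If $\partial_tu=\Div\sigma$ in $Q_1$ with $|Du|\le1$ and $|\sigma|\le L$, then
\begin{equation}\label{time}
|u(x,t)-u(x,t')|\le C|t-t'|^{1/2}\qquad\text{for }|x|\le\tfrac78 .
\end{equation}
Indeed, testing with a spatial mollifier of radius $r$ bounds the left-hand side by $2r+C|t-t'|/r$, and we take $r=|t-t'|^{1/2}/12$.

\subsection{Normalized and regular vector fields}

Put $\mathbf 1(\xi_1,\xi_2)=1$ if $\max\{|\xi_1|,|\xi_2|\}\ge\frac1{16}$, and $\mathbf 1(\xi_1,\xi_2)=0$ otherwise. We call a vector field on $Q_1$ \textbf{normalized with modulus $\omega$} if, for $|\xi_1|,|\xi_2|\le4$,
\begin{align}
|a(z,\xi_1)|&\le L,\label{N1}\\
\big(a(x,t,\xi_1)-a(y,t,\xi_2)\big)\cdot(\xi_1-\xi_2)&\ge\nu\,\mathbf 1(\xi_1,\xi_2)|\xi_1-\xi_2|^s-\omega(|x-y|)^{s'}.\label{N2}
\end{align}
We call it \textbf{regular} if it is smooth in $(x,\xi)$ with bounded first derivatives, $D_\xi a$ is uniformly positive definite, and $a(z,\xi)=\Lambda\xi$ for $|\xi|\ge K$, with constants $\Lambda,K>0$. For regular fields, the theory of monotone operators solves the Cauchy--Dirichlet problem for all data in $L^2(W^{1,2})\cap C(L^2)$ with time derivative in $L^2(W^{-1,2})$. The next observation is in the spirit of Chipot and Evans \cite{CE}.

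\begin{Lem}\label{Lreg}
Let $a$ be regular and let $v$ solve \eqref{Sys} in $Q_\varrho$ with $Dv\in L^2$. Then $D^2v\in L^2_{\rm loc}$, and
\[
\|Dv\|_{L^\infty(Q_{3\varrho/4})}\le K+C(n,\Lambda)\Big(\fint_{Q_\varrho}|Dv|^2dz\Big)^{1/2}.
\]
\end{Lem}

\begin{proof}
Difference quotients give $D^2v\in L^2_{\rm loc}$ and $\partial_tD_lv=\Div D_l\sigma$, where $\sigma=a(z,Dv)$. On $\{|Dv|>K\}$ we have $D_l\sigma=\Lambda DD_lv$. Let $G(\xi)=(|\xi|-K)_+^2$, test with $\varphi\,\partial_{\xi_l}G(Dv)$ for $\varphi\ge0$, and sum over $l$. Since $G$ is convex, $G(Dv)$ is a subsolution of $\partial_t-\Lambda\Delta$. The mean value estimate for subsolutions gives the claim.
\end{proof}

\subsection{Truncation of monotone fields}

Fix smooth functions $\chi,\theta:[0,\infty)\to[0,1]$ with the following properties: $\chi=1$ on $[0,3]$, $\chi=0$ on $[4,\infty)$ and $|\chi'|\le2$, while $\theta$ is non-decreasing, $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Put $B(\xi)=\theta(|\xi|)\xi$. Then $DB\ge0$ everywhere and $DB=I$ for $|\xi|\ge2$. If $|\xi_1|\ge3$, at least one fifth of the segment $[\xi_1,\xi_2]$ lies in $\{|\xi|\ge2\}$. Hence
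\begin{equation}\label{Bmon}
\big(B(\xi_1)-B(\xi_2)\big)\cdot(\xi_1-\xi_2)\ge\tfrac15|\xi_1-\xi_2|^2\qquad\text{if }|\xi_1|\ge3 .
\end{equation}

\begin{Lem}\label{Ltrunc}
Let $b$ be monotone on $\{|\xi|\le4\}$ with $|b|\le L$, and set $T_Lb(\xi)=\chi(|\xi|)b(\xi)+15L\,B(\xi)$. Then $T_Lb=b$ for $|\xi|\le1$, the field $T_Lb-b$ is monotone on $\{|\xi|\le3\}$, and
\[
\big(T_Lb(\xi_1)-T_Lb(\xi_2)\big)\cdot(\xi_1-\xi_2)\ge|\xi_1-\xi_2|^2\qquad\text{if }\max\{|\xi_1|,|\xi_2|\}\ge3 .
\]
\end{Lem}

\begin{proof}
Only the last assertion needs proof. Let $|\xi_2|\le|\xi_1|$. If $|\xi_2|\ge4$, the term $\chi b$ vanishes at both points. Otherwise its increment is
\[
\chi(|\xi_1|)\big(b(\xi_1)-b(\xi_2)\big)+\big(\chi(|\xi_1|)-\chi(|\xi_2|)\big)b(\xi_2),
\]
which contributes at least $-2L|\xi_1-\xi_2|^2$. By \eqref{Bmon} the term $15LB$ contributes at least $3L|\xi_1-\xi_2|^2$.
\end{proof}

\section{Exponential moments of difference quotients}\label{SExp}

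In this section $N=1$, the field $a$ is normalized with modulus $\omega$, and $u$ solves \eqref{Sys} in $Q_1$ with $|Du|\le1$. Our aim is the following estimate.

\begin{Prop}\label{P1}
There is $\delta=\delta(\mathfrak C)\in(0,1)$ such that $|u|\le\delta$ and $\int_0^1\omega(r)^{\frac1{s-1}}\frac{dr}r\le\delta$ imply $|Du|\le\frac14$ a.e.\ in $Q_{1/2}$.
\end{Prop}

We compose $u$ with the nearest point projection onto $\overline{Q_{7/8}}$. Then $u$ is defined on $\R^{n+1}$ and satisfies $|Du|\le1$ and \eqref{time} everywhere. Fix a unit vector $e$ and a point $z_0\in Q_{1/2}$, and move $z_0$ to the origin. The equation then holds in $Q_{3/8}$. For $h,\eps,\varrho>0$ we write $\tau_hf=f(\cdot+he,\cdot)-f$ and
\[
g=g_h=\frac{\tau_hu}h,\qquad E=\exp\Big(\frac{g-\frac18}\eps\Big),\qquad
d_\varrho=\frac{|x|}\varrho+\frac{|t|}{\varrho^2},\qquad\eta=\eta_\varrho=\frac{c_n}{\varrho^{n+2}}e^{-d_\varrho},
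\]
where $c_n$ is chosen so that $\int\eta\,dz=1$. Note that $|g|\le1$. We set
\[
Z(h,\eps,\varrho)=\int_{\R^{n+1}}\eta E\,dz\qquad\text{and}\qquad W=1+Z .
\]
Let $\eps_*,c_*\in(0,\frac18]$ be constants depending on $\mathfrak C$, to be fixed in Lemma \ref{Lhalf}. The pair $(\eps,\varrho)$ is \textbf{admissible} if
\begin{equation}\label{adm}
\eps\le\eps_*,\qquad\varrho\le\eps^2,\qquad\omega(r)\le c_*\eps^{s-1},\qquad\text{where }r:=\eps^s\varrho .
\end{equation}

\subsection{A weighted Caccioppoli inequality}

\begin{Lem}\label{Lcacc}
Let $(\eps,\varrho)$ be admissible and $0<h\le r$. Let $S$ be the set of points of $Q_{1/8}$ where $\mathbf 1\big(Du,Du(\cdot+he,\cdot)\big)=1$. Then
\[
\int_S\eta E\,|\tau_hDu|^s\,dz\le C(c_*+\eps)\,\eps^sZ .
\]
\end{Lem}

\begin{proof}
With $\sigma=a(z,Du)$ we have $\partial_tg=h^{-1}\Div\tau_h\sigma$ in $Q_{1/4}$. Let $\varphi=\zeta\eta$, where $\zeta\in C_0^\infty(Q_{1/4},[0,1])$ equals one on $Q_{1/8}$. We test with $\varphi E$. This is justified by Steklov averages, since $g$, $Dg$ and $\sigma$ are bounded. Using $E\,\partial_tg=\eps\,\partial_tE$ and $DE=E\,\tau_hDu/(\eps h)$, we obtain
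\[
\int\varphi E\,\tau_h\sigma\cdot\tau_hDu\,dz=\eps^2h^2\int E\,\partial_t\varphi\,dz-\eps h\int E\,\tau_h\sigma\cdot D\varphi\,dz .
\]
We have $|\tau_h\sigma|\le2L$, $|D\varphi|\le C\eta/\varrho$, $|\partial_t\varphi|\le C\eta/\varrho^2$ and $h/\varrho\le\eps^s$. So the right-hand side is at most $C\eps^{s+1}Z$. On the left we use \eqref{N2} and $\omega(h)^{s'}\le c_*\eps^s$.
\end{proof}

\subsection{Halving the step}

We keep $\eps$ and $\varrho$ fixed and denote derivatives in $h$ by primes. We abbreviate $X=D_eu(x,t)$ and $Y=D_eu(x+he,t)$.

\begin{Lem}\label{Lid}
The function $h^2Z'$ is locally Lipschitz on $(0,\infty)$, tends to zero as $h\downarrow0$, and satisfies
\begin{equation}\label{id}
(h^2Z')'=\frac1{\eps^2}\int\eta E\,(X-g)(Y-g)\,dz-h\int D_e\eta\;E\,\Big(1+\frac{Y-g}\eps\Big)\,dz
\end{equation}
for almost every $h$.
\end{Lem}

\begin{proof}
For fixed $x$ we have $\partial_hg=(Y-g)/h$. Hence
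\[
h^2Z'=\frac1\eps\int\eta E\,(hY-\tau_hu)\,dz .
\]
In particular $|h^2Z'|\le2h\eps^{-1}e^{1/\eps}$. Now substitute $x=y-he$. For fixed $(y,t)$ the factor $Y=D_eu(y,t)$ no longer depends on $h$. The integrand is therefore locally Lipschitz in $h$, with an integrable Lipschitz constant, and
\[
\partial_h\eta=-D_e\eta,\qquad\partial_hE=E\,\frac{X-g}{\eps h},\qquad\partial_h(hY-\tau_hu)=Y-X .
\]
Since $hY-\tau_hu=h(Y-g)$, this gives
\[
(h^2Z')'=-\frac h\eps\int D_e\eta\,E\,(Y-g)\,dz+\frac1{\eps^2}\int\eta E\,(X-g)(Y-g)\,dz+\frac1\eps\int\eta E\,(Y-X)\,dz .
\]
The last term equals $h\int\eta\,D_eE\,dz=-h\int D_e\eta\,E\,dz$.
\end{proof}

\begin{Lem}\label{Lhalf}
The constants $\eps_*$ and $c_*$ can be chosen so that every admissible pair satisfies
\[
W(\tfrac r2,\eps,\varrho)\le3\,W(r,\eps,\varrho).
\]
\end{Lem}

\begin{proof}
Let $0<h\le r$. Two parts of the first integral in \eqref{id} are negligible. Outside $Q_{1/8}$ we have $d_\varrho\ge1/(64\varrho)\ge1/(64\eps^2)$. Hence, if $\eps_*$ is small,
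\[
\int_{\R^{n+1}\setminus Q_{1/8}}\eta E\,dz\le Ce^{\frac1\eps-\frac1{128\eps^2}}\le\eps^3
\qquad\text{and}\qquad
\int_{\{g<1/16\}}\eta E\,dz\le e^{-\frac1{16\eps}}\le\eps^3 .
\]
At every point, $(X-g)(Y-g)\ge-\frac14|X-Y|^2\ge-1$. If the product is negative, then $\max\{X,Y\}>g$. So a point of $Q_{1/8}$ where $g\ge\frac1{16}$ and the product is negative belongs to $S$. H\"older's inequality and Lemma \ref{Lcacc} yield
\[
\int\eta E\,(X-g)(Y-g)\,dz\ge-\int_S\eta E\,|\tau_hDu|^2dz-2\eps^3\ge-C(c_*+\eps)^{2/s}\eps^2Z-2\eps^3 .
\]
The second term in \eqref{id} is bounded by $3hZ/(\eps\varrho)\le3\eps Z$. We can therefore fix $\eps_*$ and $c_*$ so that
\[
(h^2W')'\ge-\tfrac18W\qquad\text{a.e.\ on }(0,r].
\]
Let $A=\sup_{0<h\le r}h^{1/2}W(h)$, which is finite. Integration from $0$ gives $-h^2W'(h)\le\frac14Ah^{1/2}$. A second integration, from $h$ to $r$, gives $W(h)\le W(r)+\frac12Ah^{-1/2}$. Thus $A\le r^{1/2}W(r)+\frac12A$, and $W(r/2)\le2\sqrt2\,W(r)$.
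\end{proof}

\subsection{Changing the parameters}

\begin{Lem}\label{Lchange}
Let $(\eps,\varrho)$ be admissible, $h=r/2$, $q\ge1$ and $\varrho/2\le\tilde\varrho\le\varrho/q$. Then, with $m=(n+2)(s+1)$,
\[
W(h,\eps/q,\tilde\varrho)\le C\,(C\eps^{-m})^{q-1}\,W(h,\eps,\varrho)^q .
\]
\end{Lem}

\begin{proof}
Let $\psi=(g-\frac18)/\eps-d_\varrho$ and $Z=Z(h,\eps,\varrho)$. By $|Du|\le1$ and \eqref{time}, the oscillation of $\psi$ on any cylinder of radius $\eps h$ is at most $C$. Therefore
\[
\sup e^\psi\le C\Big(\frac\varrho{\eps h}\Big)^{n+2}Z\le C\eps^{-m}Z .
\]
Since $d_{\tilde\varrho}\ge q\,d_\varrho$, it follows that
\[
Z(h,\eps/q,\tilde\varrho)\le2^{n+2}\frac{c_n}{\varrho^{n+2}}\int e^{q\psi}dz\le2^{n+2}(C\eps^{-m}Z)^{q-1}Z .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{P1}}

Let $\eps_0\le\eps_*$ be chosen below, and let $\lambda=2^{1/(s+2)}$. For $j\ge0$ define
\[
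r_j=2^{-j}\eps_0^{s+2},\qquad w_j=\Big(\frac{\omega(r_j)}{c_*}\Big)^{\frac1{s-1}},\qquad
\eps_{j+1}=\max\Big\{\frac{\eps_j}\lambda,\,w_{j+1}\Big\},\qquad\varrho_j=\frac{r_j}{\eps_j^s}.
\]
We have $\sum_jw_j\le C\delta$. Choose $\delta$, depending on $\eps_0$, so that $\sum_jw_j\le\eps_0$ and $\delta\le r_0/16$. Then $\eps_j\ge w_j$ for all $j$. As $w_j$ is non-increasing, $q_j:=\eps_j/\eps_{j+1}$ lies in $[1,\lambda]$. From $\eps_{j+1}\le\eps_j/\lambda+w_{j+1}$ we get
\begin{equation}\label{sum}
\sum_{j\ge0}\eps_j\le C\eps_0 .
\end{equation}
Since $\eps_j^{s+2}\ge2^{-j}\eps_0^{s+2}=r_j$, each pair $(\eps_j,\varrho_j)$ is admissible. Moreover, $\varrho_{j+1}=\frac12q_j^s\varrho_j$ lies in $[\varrho_j/2,\varrho_j/q_j]$.

Set $F_j=\eps_j\log W(r_j,\eps_j,\varrho_j)$. Lemmas \ref{Lhalf} and \ref{Lchange} give
\[
F_{j+1}\le F_j+C\eps_j+C(\eps_j-\eps_{j+1})\log\frac1{\eps_j}.
\]
Since $g_{r_0}\le2\delta/r_0\le\frac18$, we have $F_0\le\eps_0\log2$. Summing and using \eqref{sum}, we find
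\[
F_j\le C\eps_0+C\int_0^{\eps_0}\log\frac1\eps\,d\eps\le\frac18\qquad\text{for all }j,
\]
provided $\eps_0=\eps_0(\mathfrak C)$ is small. By Jensen's inequality,
\[
\int\eta_{\varrho_j}\,g_{r_j}\,dz\le\frac18+F_j\le\frac14 .
\]
The parameters do not depend on $z_0$. In the original coordinates we have thus shown that $\eta_{\varrho_j}*g_{r_j}\le\frac14$ in $Q_{1/2}$. As $j\to\infty$, these functions converge to $D_eu$ in the sense of distributions. Since $e$ was arbitrary, the proposition follows.\qed

\section{Level set estimates for Uhlenbeck systems}\label{SUhl}

In this section $N\ge2$ and $s=2$. The field $a$ is regular, normalized with modulus $\omega$, and has Uhlenbeck structure. For a fixed $x_0$ we consider the frozen field
\[
b(t,\cdot)=T_L\big[a(x_0,t,\cdot)\big].
\]
By Lemma \ref{Ltrunc} it is regular, with $K=4$ and $\Lambda=15L$, and it has the form $b(t,\xi)=\gamma(t,|\xi|)\xi$. By \eqref{N2} with $x=y$ we have $D_\xi b\ge\nu I$ for $|\xi|\ge\frac1{16}$.

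\subsection{A stable maximum principle for the frozen system}

\begin{Lem}\label{Lfrozen}
Let $\partial_tv=\Div b(t,Dv)$ in $Q_\varrho(z_0)$, with $\fint_{Q_\varrho(z_0)}|Dv|^2dz\le4$. Then for every $\ell\ge\frac18$,
\[
\|Dv\|_{L^\infty(Q_{\varrho/2}(z_0))}\le\ell+C\Big(\fint_{Q_\varrho(z_0)}(|Dv|-\ell)_+^2\,dz\Big)^{\frac1{n+4}}.
\]
\end{Lem}

\begin{proof}
We rescale to $Q_1$ and write $w=|Dv|$ and $\sigma=b(t,Dv)$. By Lemma \ref{Lreg}, $w+|\sigma|\le C$ in $Q_{3/4}$. Summing over repeated indices, the chain rule gives
\begin{equation}\label{Uid}
D_l\sigma_i^\alpha\,D_lv^\alpha=w\,(\mathbb A\,Dw)_i,\qquad\mathbb A=\gamma I+\frac{\gamma'}w\,Dv^TDv ,
\end{equation}
where $\gamma'$ is the derivative in $|\xi|$. The eigenvalues of $\mathbb A$ lie between $\gamma$ and $\gamma+w\gamma'$, which are the eigenvalues of $D_\xi b$. So $\mathbb A\ge\nu I$ where $w\ge\frac1{16}$.

Let $\kappa\ge\frac18$ and $\psi=(w-\kappa)_+$, and let $\zeta\in C_0^\infty(Q_{3/4},[0,1])$. We test $\partial_tD_lv=\Div D_l\sigma$ with $\zeta^2\psi D_lv$, up to an arbitrary time. The parabolic term is $\int\zeta^2\partial_t\Psi$, where
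\[
\Psi=\int_0^w(r-\kappa)_+\,r\,dr,\qquad\tfrac1{16}\psi^2\le\Psi\le C\psi^2 .
\]
By \eqref{Uid}, the diffusion terms without a derivative of $\zeta$ are at least $\nu\zeta^2\psi|D^2v|^2+\frac\nu8\zeta^2|D\psi|^2$. In the remaining term we move the derivative off the flux, as in \cite{FF}:
\begin{align*}
\Big|\int D_l\sigma_i^\alpha\,\psi D_lv^\alpha D_i\zeta^2\,dz\Big|
&=\Big|\int\sigma_i^\alpha\,D_l\big(\psi D_lv^\alpha D_i\zeta^2\big)\,dz\Big|\\
&\le C\int\zeta|D\zeta|\big(|D\psi|+\psi|D^2v|\big)+\psi|D^2\zeta^2|\,dz .
\end{align*}
Young's inequality and $\psi\le C$ then give
\begin{equation}\label{Ucacc}
\sup_t\int(\zeta\psi)^2dx+\int|D(\zeta\psi)|^2dz\le C\int_{\{w>\kappa\}}|D\zeta|^2+|D^2\zeta|+|\partial_t\zeta|\,dz .
\end{equation}

For $\eps>0$ let $\kappa_i=\ell+2\eps-2^{-i}\eps$, and let $Y_i$ be the measure of $\{w>\kappa_i\}\cap Q_{1/2+2^{-i-2}}$. From \eqref{Ucacc} and \eqref{Sob} we obtain
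\[
(2^{-i-1}\eps)^{2+\frac4n}\,Y_{i+1}\le C\,(4^iY_i)^{1+\frac2n}.
\]
By \cite[Chapter I, Lemma 4.1]{D}, $Y_i\to0$ if $Y_0\le c\,\eps^{n+2}$, and in that case $w\le\ell+2\eps$ in $Q_{1/2}$. Since $Y_0\le\eps^{-2}\int_{Q_1}(w-\ell)_+^2dz$, the claim follows.
\end{proof}

\subsection{Comparison and iteration}

\begin{Prop}\label{P2}
There is $\delta=\delta(\mathfrak C,\beta)\in(0,1)$ with the following property. If $\omega(r)\le\delta r^\beta$, and $u$ solves \eqref{Sys} in $Q_1$ with $|Du|\le1$ and $|u|\le\delta$, then $|Du|\le\frac14$ a.e.\ in $Q_{1/2}$.
\end{Prop}

\begin{proof}
Let $z_0\in Q_{1/2}$, $\varrho_j=2^{-j-2}$ and $Q^j=Q_{\varrho_j}(z_0)$. Let $v_j$ solve the frozen system in $Q^j$ with $v_j=u$ on the parabolic boundary. For $z\in Q^j$, $|\xi_2|\le1$ and every $\xi_1$ we have
\[
\big(b(t,\xi_1)-a(z,\xi_2)\big)\cdot(\xi_1-\xi_2)\ge\nu\,\mathbf 1(\xi_1,\xi_2)|\xi_1-\xi_2|^2-\omega(\varrho_j)^2 .
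\]
For $|\xi_1|\le3$ this follows from \eqref{N2}, because $B$ is monotone and $B(\xi_2)=0$. For $|\xi_1|\ge3$ the left-hand side is at least $3L|\xi_1-\xi_2|^2-2L|\xi_1-\xi_2|\ge|\xi_1-\xi_2|^2$, by \eqref{Bmon}. Testing the difference of the two systems with $v_j-u$ therefore gives
\begin{equation}\label{comp}
\fint_{Q^j}\Delta_j^2\,dz\le C\delta^24^{-j\beta},\qquad\text{where }\Delta_j=\mathbf 1(Dv_j,Du)\,|Dv_j-Du| .
\end{equation}
For every $\ell\ge\frac18$ we have $\big|(|Dv_j|-\ell)_+-(|Du|-\ell)_+\big|\le\Delta_j$. In particular $|Dv_j|\le1+\Delta_j$, so Lemma \ref{Lfrozen} applies to $v_j$ if $\delta$ is small.

We claim that, for suitable constants $C_1$ and $C_2$, the levels $\ell_0=\frac18$, $\ell_{j+1}=\ell_j+C_2(\delta4^{-j\beta})^{1/(n+4)}$ satisfy
\begin{equation}\label{ind}
\fint_{Q^j}(|Du|-\ell_j)_+^2\,dz\le C_1\delta4^{-j\beta}.
\end{equation}
Testing \eqref{Sys} with $\zeta u$, where $\zeta$ is a cut-off function equal to one on $Q_{3/4}$, gives $\int\zeta\,a(z,Du)\cdot Du\,dz\le C\delta$. Since $a(z,0)=0$, \eqref{N2} yields \eqref{ind} for $j=0$. If \eqref{ind} holds for $j$, then \eqref{comp} and Lemma \ref{Lfrozen} give $|Dv_j|\le\ell_{j+1}$ in $Q^{j+1}$. Hence $(|Du|-\ell_{j+1})_+\le\Delta_j$ there, and \eqref{comp} gives \eqref{ind} for $j+1$, with a constant independent of $C_1$ and $C_2$. This proves the claim.

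For small $\delta$ we have $\ell_j\le\frac14$ for all $j$. By \eqref{ind}, $|Du(z_0)|\le\frac14$ if $z_0$ is a Lebesgue point of $Du$.
\end{proof}

\section{Approximation by regular problems}\label{SApp}

In this section $a$ satisfies \eqref{A1}--\eqref{A3} on $Q_1$. For $k\ge1$ we put $\Gamma_k(M)=\min\{M,k\}^{p-2}$. Note that $M\,\Gamma_k(M)$ is increasing in $M$.

\begin{Lem}\label{Lfield}
For $k\ge1$ and $0<\iota<\min\{\frac14,k^{p-2}\}$ there is a regular field $\hat a=\hat a_{k,\iota}$ on $Q_{3/4}$ with the following properties. For all $M\ge32$ and $|\xi_1|,|\xi_2|\le4$,
\begin{align}
\frac{|\hat a(z,M\xi_1)|}{M\Gamma_k(M)}&\le C,\label{F1}\\
\frac{\hat a(x,t,M\xi_1)-\hat a(y,t,M\xi_2)}{M\Gamma_k(M)}\cdot(\xi_1-\xi_2)&\ge c\,\mathbf 1(\xi_1,\xi_2)|\xi_1-\xi_2|^s-C\omega(|x-y|)^{s'}.\label{F2}
\end{align}
For $|\xi|\le k-1$ we have $|\hat a(z,\xi)|\le C(1+|\xi|)^{p}$, and $\hat a(z,\xi)\to a(z,\xi)$ as $\iota\downarrow0$. If $a$ has Uhlenbeck structure, so does $\hat a$.
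\end{Lem}

\begin{proof}
Apply Lemma \ref{Ltrunc} to $k^{1-p}a(z,k\,\cdot)$, with $L'=5^{p-1}L$ in place of $L$, and scale back. This produces the field
\[
a_k(z,\xi)=\chi(|\xi|/k)\,a(z,\xi)+15L'k^{p-1}B(\xi/k).
\]
Write $m=\mu+|\xi_1|+|\xi_2|$. From \eqref{A1} and \eqref{A3} we get
\[
|a_k(z,\xi_1)|\le Cm\Gamma_k(m),\qquad|a_k(x,t,\xi_1)-a_k(y,t,\xi_1)|\le C\omega(|x-y|)\,m\Gamma_k(m).
\]
Moreover,
\[
\big(a_k(z,\xi_1)-a_k(z,\xi_2)\big)\cdot(\xi_1-\xi_2)\ge c\,m^2\Gamma_k(m)\Big(\frac{|\xi_1-\xi_2|}m\Big)^s .
\]
If $|\xi_1|,|\xi_2|\le3k$, this follows from \eqref{A2}. Otherwise it follows from Lemma \ref{Ltrunc} and $|\xi_1-\xi_2|\le m$. By Young's inequality,
\[
\big(a_k(x,t,\xi_1)-a_k(y,t,\xi_2)\big)\cdot(\xi_1-\xi_2)\ge m^2\Gamma_k(m)\Big[c\Big(\frac{|\xi_1-\xi_2|}m\Big)^s-C\omega(|x-y|)^{s'}\Big].
\]
To obtain $\hat a$, mollify $a_k$ in $x$ and in $\xi$ with radial kernels of radius $\iota$, and add $\iota\xi$. The result is regular, and Uhlenbeck structure is preserved.

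We apply the above inequalities to $M\xi_1-\xi'$ and $M\xi_2-\xi'$, where $|\xi'|\le\iota$, and average. For these vectors $m\le11M$. If $\mathbf 1(\xi_1,\xi_2)=1$, then also $m\ge M/32$. Since $\iota\le\Gamma_k(M)$, we arrive at \eqref{F1} and \eqref{F2}. The remaining assertions hold because $a_k=a$ for $|\xi|\le k$ and $a$ is continuous in $(x,\xi)$.
\end{proof}

\begin{Lem}\label{Lsol}
Suppose that $N=1$ or that $a$ has Uhlenbeck structure. Let $u$ be a weak solution in $Q_1$ with $|u|\le H$, where $H\ge1$. Then there are $k_i\to\infty$, $\iota_i\to0$ and solutions $v_i$ of $\partial_tv_i=\Div\hat a_{k_i,\iota_i}(z,Dv_i)$ in $Q_{3/4}$ such that
\[
v_i\to u\quad\text{in }L^2(Q_{3/4})\qquad\text{and}\qquad|v_i|\le C_0H,\quad C_0=C_0(\mathfrak C)\ge1 .
\]
\end{Lem}

\begin{proof}
Let $u_i$ and $\sigma_i$ be space-time mollifications of $u$ and $a(z,Du)$, so that $\partial_tu_i=\Div\sigma_i$ in $Q_{3/4}$. Then $\sigma_i-a(z,Du_i)\to0$ in $L^{p'}(Q_{3/4})$. For $k\ge1+\|Du_i\|_\infty$, the function $f_i=\sigma_i-\hat a_{k,\iota}(z,Du_i)$ is bounded independently of $k$ and $\iota$. Choose such a $k_i\ge i$ with $c_1k_i^{p-1}\ge\|f_i\|_\infty$, where $c_1$ is the constant in \eqref{coerc}. Then choose $\iota_i$ so small that $f_i\to0$ in $L^{p'}$. Let $v_i$ be the solution with parabolic boundary values $u_i$.

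Write $\hat a=\hat a_{k_i,\iota_i}$, $\Delta=Dv_i-Du_i$ and $\mathcal D=\big(\hat a(z,Dv_i)-\hat a(z,Du_i)\big)\cdot\Delta\ge0$. Testing with $v_i-u_i$ gives
\[
\frac12\sup_t\int|v_i-u_i|^2dx\le\int\big(|f_i||\Delta|-\mathcal D\big)_+dz .
\]
Where $|\Delta|\ge2|Du_i|+64$, inequality \eqref{F2} with $x=y$ and $M=|Dv_i|$ shows that
\begin{equation}\label{coerc}
\mathcal D\ge c_1\min\{|\Delta|,k_i\}^{p-1}|\Delta| .
\end{equation}
So the integrand vanishes unless $|\Delta|\le C\big(1+|Du_i|+|f_i|^{1/(p-1)}\big)$. By H\"older's inequality the integral tends to zero, and hence $v_i\to u$ in $L^2$.

In the Uhlenbeck case we test with $(v_i\cdot e-H)_+e$ for unit vectors $e\in\R^N$ and find $|v_i|\le H$. Now let $N=1$ and $q=\min\{p,2\}$. By \eqref{F1} and \eqref{F2} we have $\hat a(z,\xi)\cdot\xi\ge c|\xi|^q-C$. Testing with $(v_i-\kappa)_+$ and using \eqref{Sob}, we get
\[
(\kappa'-\kappa)^{q(1+\frac2n)}\,|\{v_i>\kappa'\}|\le C\,|\{v_i>\kappa\}|^{1+\frac qn}\qquad\text{for }\kappa'>\kappa\ge H .
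\]
Stampacchia's lemma gives $v_i\le H+C$. The lower bound is obtained in the same way.
\end{proof}

\section{Everywhere gradient regularity}\label{SPf}

\subsection{Proof of Theorems \ref{T1} and \ref{T3}}

We subtract a constant from $u$ and pass to $u(x_0+Rx,t_0+R^2t)/R$. This is a solution in $Q_1$ with
\[
|u|\le H:=1+\frac1R\osc_{Q_R(z_0)}u,
\]
and the modulus $\omega$ is replaced by $\omega(R\,\cdot)$. Let $\delta$ be the number from Proposition \ref{P1}, respectively Proposition \ref{P2}, for the constants in \eqref{F1} and \eqref{F2}. Put
\[
M_0=\Big(\frac{32C_0H}\delta\Big)^{\max\{1,2/p\}}.
\]
Let $v=v_i$ be one of the solutions from Lemma \ref{Lsol}, with $k=k_i\ge M_0$. It suffices to show that $|Dv|\le M_0$ in $Q_{1/2}$, since this bound passes to the limit.

For $j\ge1$ set
\[
M_j=4^jM_0,\qquad r_j=\frac{C_0H}{\delta M_j},\qquad\vartheta_j=\frac{r_j^2}{\Gamma_k(M_j)},
\]
and for $j\ge0$ let $\varrho_j=\frac12+\sum_{l=1}^j(r_l+\sqrt{\vartheta_l})$. Since $\Gamma_k(M_j)\ge4^{-j}M_0^{p-2}$, we have
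\[
\varrho_j\le\frac12+\frac{C_0H}\delta\big(M_0^{-1}+M_0^{-p/2}\big)\le\frac9{16}.
\]
By Lemma \ref{Lreg}, $Dv$ is bounded on $Q_{9/16}$. Hence, for all large $j$,
\begin{equation}\label{down}
|Dv|\le M_j\qquad\text{in }Q_{\varrho_j}.
\end{equation}
Assume \eqref{down} for some $j\ge1$, and let $(x_1,t_1)\in Q_{\varrho_{j-1}}$. On $Q_1$ define
\[
\tilde v(x,t)=\frac{v(x_1+r_jx,\,t_1+\vartheta_jt)}{M_jr_j},\qquad
\tilde a(x,t,\xi)=\frac{\hat a(x_1+r_jx,\,t_1+\vartheta_jt,\,M_j\xi)}{M_j\Gamma_k(M_j)}.
\]
Then $\partial_t\tilde v=\Div\tilde a(z,D\tilde v)$, $|D\tilde v|\le1$ and $|\tilde v|\le\delta$. By Lemma \ref{Lfield}, $\tilde a$ is regular and normalized with modulus $C\omega(R\,\cdot)$. If $R\le R_0$ with $R_0$ small, this modulus meets the smallness assumption of Proposition \ref{P1}, respectively Proposition \ref{P2}. We conclude that $|Dv|\le M_j/4$ near $(x_1,t_1)$. So \eqref{down} holds for $j-1$, and by downward induction for $j=0$.\qed

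\subsection{Proof of Theorem \ref{T4}}

In case (i) the solution is locally bounded and locally H\"older continuous \cite[Chapters III--V]{D}. In all three cases, therefore, the field $a(z,u(z),\xi)$ locally satisfies \eqref{A1}--\eqref{A3} with $\mu=0$, $s=2$ and a power type modulus. By Theorems \ref{T1} and \ref{T3}, $Du$ is locally bounded. It remains to verify the second condition in \eqref{crit} at a given point $z_0$.

\textbf{Step 1: Blow-ups.} By \eqref{time}, the functions $u_r(x,t)=\big(u(x_0+rx,t_0+r^2t)-u(z_0)\big)/r$ are precompact for locally uniform convergence as $r\downarrow0$. By \eqref{B2}, the rescaled fields converge to $b=a(z_0,u(z_0),\cdot)$. Test the difference of the systems for $u_r$ and $u_{r'}$ with a cut-off function times $u_r-u_{r'}$. By \eqref{A2}, the gradients converge in $L^p_{\rm loc}$ along every locally uniformly convergent sequence. Each limit $v$ has bounded gradient and solves $\partial_tv=\Div b(Dv)$ in $\R^{n+1}$. The set of these blow-ups is compact and invariant under the parabolic scaling. It suffices to find a blow-up with constant gradient.

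\textbf{Step 2: A weak Harnack inequality.} Let $v$ be a blow-up and $m=\|Dv\|_\infty$. We may assume $m>0$. If $N=1$, choose a unit vector $e$ with $\operatorname{ess\,sup}D_ev=m$, and put $w=\max\{D_ev,m/2\}$. If $N\ge2$, put $w=\max\{|Dv|^2/m,m/2\}$. We claim that for $K>1$ and $R>0$,
\begin{equation}\label{WH}
\fint_{B_{KR}\times(-KR^2,-R^2/K)}(m-w)\,dz\le C_K\essinf_{Q_{R/(2K)}}(m-w),
\end{equation}
where $C_K$ does not depend on $R$.

By scaling we may take $R=1$. Approximate $v$ on $Q_{8K}$ as in Lemma \ref{Lsol}. Here $\omega=0$, so the previous proof applies to every radius. It gives $|Dv_i|\le M'$ on $Q_{4K}$, with $M'$ depending only on $m$ and $\mathfrak C$. As in Step 1, $Dv_i\to Dv$ in $L^p_{\rm loc}(Q_{4K})$. Define $w_i$ from $v_i$ as above.

By the differentiated equation if $N=1$, and by \eqref{Uid} if $N\ge2$, the function $w_i$ is a weak subsolution of a linear equation in divergence form. Its coefficients matter only where $w_i>m/2$, and there $m/2\le|Dv_i|\le M'$. By \eqref{B1} and the lower ellipticity bound, the equation can be taken uniformly parabolic, with constants independent of large $i$. The local maximum estimate for $(w_i-m)_+$ gives $w_i\le m_i$ on $Q_{3K}$ with $m_i\to m$. We apply Moser's weak Harnack inequality \cite{Mo,Tr} to $m_i-w_i$ and let $i\to\infty$. This proves \eqref{WH}.

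\textbf{Step 3: A linear blow-up.} The right-hand side of \eqref{WH} tends to zero as $R\to\infty$. Let $\bar v$ be a limit of $v(Rx,R^2t)/R$ along a sequence $R\to\infty$. It is again a blow-up, and $|D\bar v|\le m$. By \eqref{WH}, on $\{t<0\}$ we have $D_e\bar v=m$ if $N=1$, and $|D\bar v|=m$ if $N\ge2$. In the first case $D\bar v=me$. In the second case $\bar v$ solves a heat equation with constant diffusivity, so $D\bar v$ is caloric with constant modulus, and therefore constant. In both cases $\bar v(x,t)=\xi_0x$ for $t\le0$, where $|\xi_0|=m$.

Since $\xi_0\ne0$, there are constants $c',C'>0$ such that, for $|\xi|\le m$,
\[
|b(\xi)-b(\xi_0)|\le C'|\xi-\xi_0|\qquad\text{and}\qquad\big(b(\xi)-b(\xi_0)\big)\cdot(\xi-\xi_0)\ge c'|\xi-\xi_0|^2 .
\]
Testing with $e^{-|x|}(\bar v-\xi_0x)$ and applying Gronwall's lemma, we find $\bar v=\xi_0x$ for $t>0$ as well. Hence \eqref{crit} holds at $z_0$.\qed

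\subsection{Proof of Theorem \ref{T2}}

We use the ansatz $u=x_1v(|x|)$, known from the linear examples of Jin, Maz'ya and Van Schaftingen \cite{JMV}. For a small $\kappa>0$ and $r=|x|\in(0,1)$ let
\[
v(r)=\exp\Big(\kappa\int_r^1\omega(\varrho)\frac{d\varrho}\varrho\Big),\qquad P(x)=\kappa\,\omega(r)\,\frac{x\otimes x}{r^2},\qquad P(0)=0 .
\]
As $\omega$ is concave, $|P(x)-P(y)|\le C\kappa\,\omega(|x-y|)$. We have $Du=v\,(e_1-Pe_1)$, and a direct computation shows that
\[
\sigma=v^{p-1}\Big(e_1-\frac{p-1}{n-1}\big((\operatorname{tr}P)e_1-Pe_1\big)\Big)
\]
is divergence free in $B_1\setminus\{0\}$. Moreover, $v(r)\le r^{-\kappa\omega(1)}$. For small $\kappa$, therefore, $u$ is bounded and lies in $W^{1,p}(B_1)$, and $\Div\sigma=0$ holds across the origin because $n\ge2$. Set
\[
b(x)=\frac{\sigma-|Du|^{p-2}Du}{|Du|^{p-1}},\qquad a(x,\xi)=|\xi|^{p-2}\xi+|\xi|^{p-1}b(x).
\]
The factor $v^{p-1}$ cancels in $b$. Thus $b$ is a smooth function of $P(x)$ which vanishes for $P=0$. It follows that $|b|\le C\kappa\,\omega(1)$ and $|b(x)-b(y)|\le C\kappa\,\omega(|x-y|)$. Since
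\[
\big||\xi_1|^{p-1}-|\xi_2|^{p-1}\big|\le C(p)(|\xi_1|+|\xi_2|)^{p-2}|\xi_1-\xi_2|,
\]
the field $a$ satisfies \eqref{A1}--\eqref{A3} with the stated constants if $\kappa$ is small. By construction $a(x,Du)=\sigma$, so $u$ is a stationary solution. Finally, $|Du|\ge v/2\to\infty$ as $x\to0$, because $\omega$ is not a Dini modulus.\qed

\end{document}
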